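\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\codim}{codim}

\title{Orbit Closures of Rank at Least Three in Strata of Bounded Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a $GL_2^+(\R)$-orbit closure of rank $r\ge3$ in a stratum of genus $g$ abelian differentials that has codimension $e$ in the Hodge bundle. We show that $\M$ is a locus of covers of a stratum of abelian or quadratic differentials if $r\ge2e+4$, or if $\M$ is primitive and $g>64e^3$. Thus in bounded codimension, over all genera at once, Mirzakhani's conjecture in rank at least three has at most finitely many primitive counterexamples.
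\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal H(\kappa)$ be the stratum of holomorphic one-forms on surfaces of genus $g$ whose zeros have orders $\kappa=(m_1,\dots,m_n)$. Its codimension in the Hodge bundle is
\[
e=\sum_{i=1}^n(m_i-1)=2g-2-n .
\]
The closure $\M$ of a $GL_2^+(\R)$-orbit in $\mathcal H(\kappa)$ is cut out by real linear equations in period coordinates \cite{EM,EMM}. Its \emph{rank} is half the dimension of the image of its tangent space in absolute cohomology.

Call $\M$ \emph{standard} if it is a component of a stratum, or the set of holonomy double covers of a component of a stratum of quadratic differentials. Call $\M$ a \emph{locus of covers} of $\M_0$ if its surfaces are translation covers of surfaces that form a dense subset of $\M_0$. A locus of covers of a standard orbit closure is \emph{trivial}. Finally, $\M$ is \emph{primitive} if it is the orbit closure of a surface that is not a translation cover of degree greater than one.

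Mirzakhani conjectured that orbit closures of rank greater than one are trivial. There are counterexamples of rank two \cite{MMW,EMMW}. In rank at least three the conjecture is open, and it is the central problem in the classification of orbit closures; see \cite{AW2}. We prove the following case.

\begin{theorem}\label{thm:main}
Let $\M$ be an orbit closure of rank $r\ge3$ in a stratum of genus $g$ and codimension $e$.
\begin{enumerate}
\item If $r\ge2e+4$, then $\M$ is trivial.
\item If $\M$ is primitive and $g>64e^3$, then $\M$ is standard.
\end{enumerate}
\end{theorem}

The bound in (1) does not involve the genus, and (2) applies to every rank $r\ge3$. Together with the finiteness theorem of Eskin, Filip and Wright, which concerns one stratum at a time, this gives a finiteness statement across all genera.

\begin{corollary}\label{cor:finite}
For every $e$, the strata of codimension at most $e$ contain altogether only finitely many primitive nonstandard orbit closures of rank at least three. Every nontrivial orbit closure of rank at least three in these strata is a locus of covers of one of them.
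\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the primitive nonstandard ones have genus at most $64e^3$. Each stratum contains only finitely many orbit closures of rank at least two \cite{EFW}. The second assertion follows from Lemma~\ref{lem:primitive}.
\end{proof}

Removing primitivity from (2) would amount to proving the whole conjecture. Indeed, double covers branched over many regular points turn any orbit closure into one of arbitrarily large genus and bounded codimension. We do not prove the whole conjecture. Theorem~\ref{thm:main} says nothing about minimal strata, for example, and it leaves the finitely many cases of Corollary~\ref{cor:finite} undecided.

Our starting point is Jia's theorem that complex totally geodesic submanifolds of Teichm\"uller space of dimension at least three are covering constructions \cite{Jia}. The corresponding orbit closures contain a whole linear system of differentials on each of their Riemann surfaces, and Jia recovers the covering from that linear system. A general orbit closure need not contain even a pencil. The main new point here is that, in bounded codimension, a shortage of such differentials bounds the genus.

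To make this precise, fix $(X,\omega)\in\M$, with zeros $z_1,\dots,z_n$. Let $E^{1,0}$ be the $r$-dimensional space of holomorphic forms whose absolute classes are tangent to $\M$. Put
\[
Z=\sum_{m_i\ge2}m_iz_i,\qquad V=E^{1,0}\cap H^0(X,K_X(-Z)).
\]
Note that $\deg Z\le2e$. Theorem~\ref{thm:main} follows from two results, which are valid in every stratum.

\begin{theorem}\label{thm:linear}
Let $\M$ be primitive. Suppose that on a nonempty open subset of $\M$ either $\dim V\ge4$, or $V=E^{1,0}$ and $r=3$. Then $\M$ is standard.
\end{theorem}

\begin{theorem}\label{thm:genus}
Let $\M$ be primitive of rank $r\ge2$. If $V\ne E^{1,0}$ on a nonempty open subset of $\M$, then
\[
g\le4e^2\bigl(2r+2+\log_2(2e(r+1))\bigr).
\]
\end{theorem}

\subsection{Idea of the proof}

Each $\alpha\in E^{1,0}$ is a tangent vector to $\M$. It has a canonical meromorphic lift $\partial$ to the universal curve, with poles only at the multiple zeros of $\omega$.

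If $\alpha\in V$, then $\partial$ has no poles and $X$ does not move. So $\M$ contains an open subset of $V$, and we consider the map $h:X\to Y$ defined by this linear system. As $\omega$ moves in $V$, its simple zeros sweep out $X$. Their motion produces many tangent vectors to $\M$ that change only relative periods. These vectors show that the tangent space of $\M$, in absolute cohomology, is the cohomology of a local system on $Y$. A dimension count forces the local system to have rank one, and Theorem~\ref{thm:linear} follows.

If $V\ne E^{1,0}$, then some $\partial$ has a pole. Apply it repeatedly to an abelian integral $\int\alpha'$ with $\alpha'\in E^{1,0}$. The orders of the poles increase, but the periods stay in a fixed space of dimension $2r$, because $\M$ is linear. Suitable combinations are therefore meromorphic functions on $X$ of small degree. A trace argument shows that these functions cannot all come from a proper quotient of $X$. Castelnuovo's bound then gives Theorem~\ref{thm:genus}.

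\medskip
\textbf{Where the rank hypothesis enters.}
The hypothesis $r\ge3$ is needed only for Theorem~\ref{thm:linear}. There we must move two zeros of $\omega$ independently, which a pencil does not allow. Theorem~\ref{thm:genus} holds in rank two as well.

\subsection{Related Work}

Mirzakhani and Wright classified the orbit closures of rank $g$ \cite{MW}, and Apisa and Wright extended this to rank at least $g/2+1$ \cite{AW2}. Theorem~\ref{thm:main}(1) lowers this threshold whenever $e<(g-6)/4$. Apisa proved Mirzakhani's conjecture in the hyperelliptic components of strata \cite{Ap}. Winsor \cite{Wi} and Yang \cite{Ya} obtain classification results under hypotheses on the deformations that change only relative periods. We make no such hypothesis.

Kahn and Wright related orbit closures in principal strata of quadratic differentials to totally geodesic submanifolds \cite{KW}, and this is how the theorem of \cite{Jia} applies to orbit closures. The double covers of those differentials have many double zeros, so neither that theorem nor Theorem~\ref{thm:main} contains the other.

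The idea of building the quotient surface from a linear system comes from \cite{Jia}, where conics also need separate treatment. We replace the $L^1$ argument used there by Filip's Hodge theory \cite{F1,F2} and a case of the converse to Abel's theorem \cite{Gr}. Our treatment of conics is an elementary instance of the principle that general isomonodromic deformations cannot be very unstable; see \cite{LL}. Lemma~\ref{lem:trace} rests on the equality case of the usual bound for the growth of the Hodge norm \cite{Fo}.

\subsection{Organization of the paper}

Section~\ref{sec:background} collects the facts we use about orbit closures and constructs the lifts $\partial$. Section~\ref{sec:covering} proves Theorem~\ref{thm:linear}, and Section~\ref{sec:genus} proves Theorem~\ref{thm:genus}. They are combined in Section~\ref{sec:proof}.

\section{Background and preliminaries}\label{sec:background}

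\subsection{Tangent spaces of orbit closures}

We work on a small contractible open set $U$ in the smooth part of $\M$. We pass to an orbifold chart if necessary, so that the zeros are labeled and there is a universal curve $\X\to U$. To \emph{shrink} $U$ is to replace it by a smaller nonempty open set. Our constructions are holomorphic. So after shrinking $U$ we may assume that the linear systems we consider have constant dimension, and that the maps they define form topologically trivial holomorphic families of branched covers. Compare \cite[Appendix~A]{Jia}.

Let $\Sigma=\{z_1,\dots,z_n\}$. The tangent space $T\M$ is a fixed subspace of $H^1(X,\Sigma;\C)$, defined over $\R$. Let $E$ be its image in $H^1(X;\C)$, so that $\dim E=2r$. The kernel of $H^1(X,\Sigma;\C)\to H^1(X;\C)$ is $\C^\Sigma/\C\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. Let $R\subset\C^\Sigma$ be the preimage of its intersection with $T\M$. Then $R$ is defined over $\R$ and contains $\mathbf1$. With $\rel=\dim R-1$ we have
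\[
\dim\M=2r+\rel .
\]

\begin{theorem}[\cite{AEM,F1,F2}]\label{thm:filip}
The subspace $E$ is symplectic. Both $E$ and its symplectic complement $E'$ are Hodge substructures of $H^1(X)$. Moreover $T\M$ is a mixed Hodge substructure of $H^1(X,\Sigma)$; that is, the relative class $[\alpha]$ of each $\alpha\in E^{1,0}$ lies in $T\M$.
\end{theorem}

We also use the full rank theorem of \cite{MW}: if $E'=0$, then $\M$ is a component of a stratum or a hyperelliptic locus. In either case it is standard.

\subsection{Covering constructions}

If $\M$ is primitive, then the surfaces that are not translation covers of degree greater than one are dense in $\M$, since they include a dense orbit.

\begin{lemma}\label{lem:primitive}
An orbit closure $\M$ of rank at least two is a locus of covers of a primitive orbit closure $\M_0$ of the same rank. The stratum containing $\M_0$ has codimension at most $e$.
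\end{lemma}

\begin{proof}
Take a surface with dense orbit in $\M$. It is not a torus cover, so it has a minimal translation quotient \cite{Mo}. Let $\M_0$ be the orbit closure of this quotient. Then $\M$ is a locus of covers of $\M_0$ and has the same rank \cite{AW1}. Each zero of order $m$ on the quotient has a preimage of order at least $m$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $\M$ be primitive, and let $p:X\to Y$ be a topologically trivial holomorphic family of maps of degree $d>1$ over $U$. Then $p_*\alpha=0$ for all $\alpha\in E^{1,0}$.
\end{lemma}

\begin{proof}
The operator $\pi=\frac1dp^*p_*$ on $H^1(X;\R)$ is an idempotent. It is constant on $U$ and preserves holomorphic classes. Write $\pi[\omega]=a+ib$.

Take $\lambda>1$ close to $1$, and let $X'$ be obtained from $(X,\omega)$ by changing the flat coordinates to $x'=\lambda x$, $y'=\lambda^{-1}y$. The class $a+ib$ is holomorphic on $X$, and $\lambda a+i\lambda^{-1}b$ is holomorphic on $X'$. So the Hodge norms satisfy
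\[
\|a\|_X^2=a\cdot b=\lambda^2\|a\|_{X'}^2 .
\]
Let $P\,dx'+Q\,dy'$ be the harmonic representative of $a$ on $X'$. Its energy on $X$ is at least $\|a\|_X^2$, so
\[
\int(\lambda^2P^2+\lambda^{-2}Q^2)\ \ge\ \lambda^2\int(P^2+Q^2).
\]
Hence $Q=0$. The meromorphic function $P-iQ$ is then real, and so constant. It follows that $\pi[\omega]$ is a multiple of $[\omega]$, and therefore equals $[\omega]$ or $0$.

By continuity the same alternative holds throughout $U$. The first would make $\omega$ a pullback everywhere on $U$, contrary to primitivity. So $\pi[\omega]=0$ on $U$. These classes fill an open subset of $E$, and hence $\pi E=0$.
\end{proof}

\subsection{Lifting tangent vectors to the universal curve}

Let $\alpha$ be a holomorphic section of $E^{1,0}$ over $U$, and let $c\in R$. By Theorem~\ref{thm:filip}, $v=[\alpha]+c$ is a vector field on $U$. On the fiberwise universal cover of $\X$ put
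\[
u=\int_{z_1}\omega,\qquad f=\int_{z_1}\alpha .
\]
There is a unique meromorphic vector field $\partial$ that projects to $v$ and satisfies $\partial u=f-c_1$. It descends to $\X$, because $v$ takes each absolute period of $\omega$ to the corresponding period of $\alpha$. It is holomorphic away from the zeros of $\omega$. Near $z_i$, choose the fiber coordinate $t$ with $u-u(z_i)=t^{m_i+1}$. Since $v(u(z_i))=f(z_i)+c_i-c_1$, we obtain
\begin{equation}\label{eq:lift}
\partial=v+\frac{f-f(z_i)-c_i}{(m_i+1)\,t^{m_i}}\,\frac{\partial}{\partial t}.
\end{equation}
We write $\partial_\alpha$ when $c=0$ and $\partial_c$ when $\alpha=0$. The field $\partial_\alpha$ has a pole of order at most $m_i-1$ at $z_i$. In particular it is holomorphic at the simple zeros.

An \emph{$E$-integral} is a meromorphic function $F$ on the fiberwise universal cover whose increments under deck transformations are functions on $U$ that together define a map $U\to E$. For example, $\int\alpha'$ is an $E$-integral for every section $\alpha'$ of $E^{1,0}$. Since $E$ is a fixed linear space, \emph{if $F$ is an $E$-integral, then so is $\partial F$.}

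\begin{lemma}\label{lem:relations}
Assume that $\dim V$ is constant on $U$, and let $(X,\omega)\in U$.
\begin{enumerate}
\item If $\omega'\in V$ is close to $\omega$, then $(X,\omega')\in U$.
\item Suppose that $\omega$ varies in $U$ with $X$ fixed, and that its zeros have velocities $\dot z_i$. Then $(\alpha(\dot z_i))_i\in R$ for all $\alpha\in E^{1,0}$.
\item If $c\in R$ is supported on the simple zeros, then
\[
\sum_ic_i\Res_{z_i}\frac{\alpha\beta}{\omega}=0\qquad(\alpha\in E^{1,0},\ \beta\in E'^{\,1,0}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\alpha$ be a section of $V$. By \eqref{eq:lift}, $\partial_\alpha$ is holomorphic and tangent to the sections $z_i$ with $m_i\ge2$. Its flow therefore keeps $X$ and $Z$ fixed, and hence also $E^{1,0}$ and $V$. In this trivialization the derivative of $\omega$ is $\alpha$. The flows of a frame of $V$ thus sweep out a neighborhood of $\omega$ in $V$.

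(2) The class of $\alpha$ relative to the varying set $\Sigma$ stays in $T\M$, by Theorem~\ref{thm:filip}. Its absolute part is constant, and its derivative is $(\alpha(\dot z_i))_i$.

(3) Extend $\alpha$ to a section of $E^{1,0}$. By \eqref{eq:lift}, the $E$-integral $G=\partial_c\int\alpha$ has the same polar part at $z_i$ as $-c_i\alpha/\omega$, and it has no other poles. By the Riemann bilinear relations, the sum of the residues of $G\beta$ is a constant times the cup product of $[dG]\in E$ with $[\beta]\in E'$. This product is zero.
\end{proof}

\subsection{A lemma on abelian relations}

The next statement is a special case of the converse to Abel's theorem \cite{Gr}. We include a short proof.

\begin{lemma}\label{lem:abel}
Let $Y$ be the normalization of an irreducible plane curve of degree $N\ge2$, and let $B\subset Y$ be finite. Let $y_1,\dots,y_N$ be the points cut out by a line varying near a general line. Let $\eta_j$ be a germ of a one-form at $y_j$ that continues analytically along every path in $Y\setminus B$. If $\sum_jy_j^*\eta_j=0$, then the $\eta_j$ are germs of one single-valued form on $Y\setminus B$.
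\end{lemma}

\begin{proof}
Fix $y_2$ in general position, and choose any path from $y_1$ to $y_2$ in $Y\setminus B$. Move $y_1$ along this path, taking the line through $y_1$ and $y_2$. After a small perturbation of the path, the intersection points remain distinct and avoid $B$ until $y_1$ reaches $y_2$. At that moment the line is a general tangent line.

The relation continues analytically to the lines near this tangent. For those lines, $y_1$ and $y_2$ are independent parameters, and the terms with $j>2$ are symmetric in them. Exchanging $y_1$ and $y_2$ and subtracting gives
\[
y_1^*(\eta_1-\eta_2)=y_2^*(\eta_1-\eta_2).
\]
Since $dy_1$ and $dy_2$ are independent, $\eta_1=\eta_2$. So $\eta_1$ continues to $\eta_2$ along every path. The same holds for each pair of indices.
\end{proof}

\section{Construction of the covering}\label{sec:covering}

In this section $\M$ satisfies the hypotheses of Theorem~\ref{thm:linear} on $U$. We write $\varphi=\dim V\ge3$.

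\subsection{Reconstructing the quotient surface}

Remove the base points of $V$, and let $Y$ be the normalization of the image of $X$ in $\PP(V^\vee)$. We obtain a map
\[
h:X\to Y
\]
of degree $d\ge1$. Let $B\subset Y$ be its set of branch values, let $b=|B|$, and let $g_Y$ be the genus of $Y$. If $N$ is the degree of the image curve, then
\begin{equation}\label{eq:degree}
\varphi\le N+1,\qquad\text{and}\qquad\varphi\le N\ \text{ if }g_Y\ge1 .
\end{equation}

By Lemma~\ref{lem:relations}(1), we may shrink $U$ so that $\omega$ is a general element of $V$. Its zeros are then of two kinds. The \emph{fixed} zeros are the base points of $V$, and they include all multiple zeros. The \emph{moving} zeros are simple. They form $N$ unramified fibers $h^{-1}(y_1),\dots,h^{-1}(y_N)$, where $y_1+\dots+y_N$ is a hyperplane section.

Let $\rho\in\R^\Sigma$ be orthogonal to $R$, and let $\alpha\in E^{1,0}$. Near $y_j$, write $\alpha_x$ for the branch of $\alpha$ on the sheet through $x\in h^{-1}(y_j)$, and put
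\[
\eta_j=\sum_{x\in h^{-1}(y_j)}\rho_x\alpha_x .
\]
Let $\omega$ vary in a general three-dimensional subspace of $V$. Such a subspace maps $Y$ birationally to a plane curve. The fixed zeros do not move, so Lemma~\ref{lem:relations}(2) gives $\sum_jy_j^*\eta_j=0$. By Lemma~\ref{lem:abel},
\begin{equation}\label{eq:single}
\eta_1,\dots,\eta_N\ \text{ are germs of one single-valued form on }Y\setminus B.
\end{equation}

\begin{proposition}\label{prop:birational}
If $d=1$, then $\M$ is standard.
\end{proposition}

\begin{proof}
By \eqref{eq:single}, every $\rho$ orthogonal to $R$ is constant on the moving zeros. So $R$ contains the vector with entries $1$ at $y_1$, $-1$ at $y_2$, and $0$ elsewhere. Apply Lemma~\ref{lem:relations}(3) to this vector and to a form $\alpha\in V$ that vanishes at $y_1$ but not at $y_2$. We find that every $\beta\in E'^{\,1,0}$ vanishes at $y_2$. As $\omega$ varies in $V$, the point $y_2$ fills an open set. Hence $E'=0$, and the full rank theorem applies.
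\end{proof}

\subsection{Reconstructing the cohomology}

From now on $d>1$. Let $W$ be the smallest real subsystem of the permutation local system $h_*\R$ on $Y\setminus B$ such that all forms in $E^{1,0}$ take values in $W_\C$. Its fiber is spanned by the real and imaginary parts of the vectors $(\alpha_x(y))_x$, for $\alpha\in E^{1,0}$ and $y$ in a small disc. Let $k$ be the rank of $W$.

By Lemma~\ref{lem:trace}, $W$ is orthogonal to the constants. The monodromy is transitive on the sheets, so $W$ has no nonzero invariant vector. The splitting $h_*\R=W\oplus W^\perp$ induces a splitting of Hodge structures
\[
H^1(X)=H^1(Y,W)\oplus H^1(Y,W^\perp).
\]
Here each local system is extended over $B$ by its local invariants. We regard the fiber $W_{y_j}$ as a space of vectors in $\R^\Sigma$ supported on $h^{-1}(y_j)$.

\begin{proposition}\label{prop:cohomology}
We have $W_{y_1}\oplus\dots\oplus W_{y_N}\subset R$ and $E=H^1(Y,W_\C)$.
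\end{proposition}

\begin{proof}
Let $\rho$, $\alpha$ and $\eta_j$ be as above. By \eqref{eq:single}, $\eta_j$ equals its average over the monodromy group. This average is a multiple of $h_*\alpha$, which is zero. So $\rho$ is orthogonal to each $W_{y_j}$, and the first assertion follows.

Choose $\alpha\in V$ whose hyperplane does not contain $y_1$. Then $\alpha/\omega$ is the pullback of a function on $Y$ with a simple pole at $y_1$. For $c\in W_{y_1}$ and $\beta\in E'^{\,1,0}$, Lemma~\ref{lem:relations}(3) now reads
\[
\sum_{x\in h^{-1}(y_1)}c_x\beta_x(y_1)=0 .
\]
Since $y_1$ fills an open set, $\beta$ takes values in $W^\perp_\C$. Thus $E\subset H^1(Y,W_\C)$ and $E'\subset H^1(Y,W_\C^\perp)$. Both inclusions must be equalities.
\end{proof}

In particular $W$ is determined by $E$ and the topological cover, so it is constant on $U$.

No two sheets of $h$ carry the same germ of $\omega$. Otherwise $\omega$ would descend to an intermediate cover, which primitivity excludes on a dense subset of $U$. So the local monodromy $\gamma_y$ at each $y\in B$ acts nontrivially on $W$. The Euler characteristic formula gives
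\begin{equation}\label{eq:euler}
2r=k(2g_Y-2)+\sum_{y\in B}\codim W^{\gamma_y}\ \ge\ k(2g_Y-2)+b .
\end{equation}
As $r>0$, the equality also shows that $2g_Y-2+b>0$.

\subsection{Reconstructing the stratum}

\begin{proposition}\label{prop:rankone}
The local system $W$ has rank one.
\end{proposition}

\begin{proof}
Consider the holomorphic map $\Pi:U\to\T(Y,B)$ to the Teichm\"uller space of the marked quotient. Shrink $U$ so that $\Pi$ has constant rank, and so that the set of zeros of $\omega$ that are base points of $E^{1,0}$ is constant. Along a fiber of $\Pi$, both $X$ and $h$ are fixed. We first bound the dimension of such a fiber.

Choose $\alpha\in E^{1,0}$ that vanishes at no zero of $\omega$ except the base points of $E^{1,0}$. Those base points cannot move while $X$ is fixed. By Lemma~\ref{lem:relations}(2), there is a linear map
\[
\ker d\Pi\to R\big/\bigl(\C\mathbf1\oplus(W_{y_1}\oplus\dots\oplus W_{y_N})_\C\bigr),
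\qquad \dot\omega\mapsto(\alpha(\dot z_i))_i .
\]
The moving zeros remain in fibers of $h$, so the part of $(\alpha(\dot z_i))_i$ over $y_j$ lies in $(W_{y_j})_\C$. It is therefore orthogonal to the constants. If $\dot\omega$ maps to zero, it follows that the coefficient of $\mathbf1$ vanishes. Then $\alpha(\dot z_i)=0$, and so $\dot z_i=0$, at every fixed zero. This means that $\dot\omega\in V$. Hence
\[
\dim\ker d\Pi\le\varphi+\rel-Nk .
\]
Since $\dim U=2r+\rel$ and $\dim\T(Y,B)=3g_Y-3+b$, we obtain
\[
2r+Nk\le3g_Y-3+b+\varphi .
\]
Together with \eqref{eq:euler}, this gives
\begin{equation}\label{eq:count}
(2k-3)(g_Y-1)+Nk\le\varphi .
\end{equation}

Suppose that $k\ge2$. If $g_Y\ge1$, then \eqref{eq:degree} and \eqref{eq:count} give $2N\le N$, which is false. So $g_Y=0$, and they give $(k-1)(N-2)\le0$. Thus $N=2$ and $\varphi=3$, and all the inequalities above are equalities. By the hypothesis of Theorem~\ref{thm:linear}, we have $V=E^{1,0}$ and $r=3$.

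\smallskip
\textbf{The conic case.}
Equality means that $\Pi$ is a submersion, that every $\gamma_y$ is a reflection of $W$, and that $b=2k+6$. Choose a coordinate $t$ on $Y=\PP^1$ with $\infty\notin B$. We may let the branch values $t_1,\dots,t_b$ vary freely in an open subset of $\C^b$.

The space $V$ consists of the products of one form $\psi(t)\,dt$ with the polynomials of degree at most two. Here $\psi$ is a multivalued $W_\C$-valued function with $\psi=O(t^{-4})$ at infinity. We may choose it to depend holomorphically on the $t_j$. Near $t_j$, the component of $\psi$ in the mirror of the reflection is holomorphic. The component normal to the mirror is $(t-t_j)^{-1/2}$ times a holomorphic function, and it is not identically zero because $E^{1,0}$ generates $W$.

For a general configuration, this normal component has a definite order $\nu-\frac12$, with $\nu\ge0$. Put $\psi_j=(\partial/\partial t_j)^{\nu+1}\psi$. The normal component of $\psi_j$ has order exactly $-\frac32$ at $t_j$. In all other respects $\psi_j$ satisfies the same local conditions as $\psi$.

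Let $\mathcal P_l$ be the space of holomorphic sections of $W_\C$ that are bounded near $B$ and are $O(t^l)$ at infinity. For $\theta\in\mathcal P_2$, the rational form $\langle\theta,\psi_j\rangle\,dt$ has no pole except possibly a simple one at $t_j$. Its residue must vanish, so the coefficient of $(t-t_j)^{1/2}$ in $\theta$ is zero. This holds for all $j$, and therefore $\theta'\in\mathcal P_1\subset\mathcal P_2$. Applying the same argument to $\theta'$ gives $\theta''\in\mathcal P_0$.

Since $W$ has no invariants, $\mathcal P_0=0$. So $\theta'$ is a flat invariant section and vanishes, and then so does $\theta$. Thus $\mathcal P_2=0$. On the other hand, the sections bounded near $B$ form a vector bundle on $\PP^1$ of rank $k$ and degree $-b/2$. The Riemann--Roch theorem gives
\[
\dim\mathcal P_2\ge3k-b/2=2k-3>0 .
\]
This contradiction proves that $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
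By Proposition~\ref{prop:birational}, we may assume that $d>1$. The monodromy permutes the sheets transitively and acts by signs on the real line $W$. So the branches of $\omega$ over $Y$ agree up to sign. They are distinct, and hence $d=2$ and the deck involution negates $\omega$. By Proposition~\ref{prop:cohomology}, $E^{1,0}$ is the space of all anti-invariant holomorphic forms.

Thus $U$ lies in the locus $\widehat{\mathcal Q}$ of holonomy double covers of a stratum of quadratic differentials. It remains to show that $U$ is open in $\widehat{\mathcal Q}$.

Let $P\subset Y$ consist of $B$ and the images of the fixed zeros. These points continue to nearby surfaces in $\widehat{\mathcal Q}$, as branch values or as images of zeros. So we have a local holomorphic map
\[
\Pi':\widehat{\mathcal Q}\to\T(Y,P).
\]
A form in the fiber of $\Pi'$ through $(X,\omega)$ is an anti-invariant form on $X$ that vanishes on $Z$, so it belongs to $V$. Conversely, a neighborhood of $\omega$ in $V$ lies in this fiber and in $U$, by Lemma~\ref{lem:relations}(1). So $\Pi'$ and $\Pi'|_U$ have the same fibers locally. It suffices to prove that $\Pi'|_U$ is a submersion.

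Shrink $U$ so that $\Pi'|_U$ has constant rank. Its image is then a submanifold. Take $0\ne c\in W_{y_1}\subset R$. The field $\partial_c$ is invariant under the involution, and so it descends to the family of surfaces $Y$. By \eqref{eq:lift}, it has a simple pole at $y_1$ and no other pole, and it is tangent to the sections that form $P$. Hence $d\Pi'(c)$ is the Schiffer variation at $y_1$. Up to a nonzero factor, its pairing with a quadratic differential is evaluation at $y_1$.

As $\omega$ varies in $V$, the point $(Y,P)$ is fixed and $y_1$ fills an open set. A cotangent vector annihilating the image of $\Pi'|_U$ is therefore a quadratic differential that vanishes on an open set, and so it is zero.

We conclude that $U$ is open in $\widehat{\mathcal Q}$. Both $\M$ and the component of $\widehat{\mathcal Q}$ containing $U$ have dense orbits, so they coincide.
\end{proof}

\section{The genus bound}\label{sec:genus}

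In this section $\M$ is primitive, $r\ge2$, and $V\ne E^{1,0}$ throughout $U$.

\subsection{Producing a pole}

\begin{lemma}\label{lem:pole}
There are sections $\alpha,\alpha'$ of $E^{1,0}$ such that $\partial_\alpha\int\alpha'$ has a pole.
\end{lemma}

\begin{proof}
Suppose not. We first show that every $\partial_\alpha$ is holomorphic. It suffices to do this where $\alpha\ne0$.

A holomorphic $E$-integral is the integral of a section of $E^{1,0}$ plus a function on $U$. So $\partial_\alpha$ induces a connection on $E^{1,0}$ along each integral curve of $[\alpha]$. Choose a parallel frame $\alpha_1,\dots,\alpha_r$. Away from its poles, the flow of $\partial_\alpha$ preserves these forms, and hence also the functions
\[
\frac{\alpha_i}{\alpha_j},\qquad\frac{d(\alpha_i/\alpha_j)}{\alpha_l}.
\]
These functions generate the smallest subfield of $\C(X)$ from which all of $E^{1,0}$ is pulled back. After shrinking $U$, its index is constant. The index is one, because $\omega\in E^{1,0}$ and $\M$ is primitive.

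The algebraic relations among these generators are preserved by the flow. So the family over the integral curve is a product, in which the generators do not depend on the parameter. The field $\partial_\alpha$ annihilates the generators, so it is the product vector field. In particular it is holomorphic.

As in the proof of Lemma~\ref{lem:relations}(1), it follows that $U$ contains a neighborhood of $\omega$ in $E^{1,0}$, with $X$ fixed. Let $z_i$ be a multiple zero. It remains multiple throughout this neighborhood, so every variation $\dot\omega\in E^{1,0}$ vanishes at $z_i$. Thus $z_i$ is a base point of $E^{1,0}$ and does not move. Every $\dot\omega$ then vanishes to order at least $m_i$ at $z_i$. This gives $V=E^{1,0}$, a contradiction.
\end{proof}

\subsection{Producing meromorphic functions}

Fix $\alpha$ and $\alpha'$ as in Lemma~\ref{lem:pole}, and write $\partial=\partial_\alpha$ and $F=\int\alpha'$.

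\begin{lemma}\label{lem:functions}
Let $j>r$. After shrinking $U$, the single-valued functions of the form
\begin{equation}\label{eq:combination}
G=F_0+\sum_{l=1}^ja_l\,\partial^lF,\qquad a_l\in\C,\quad dF_0\in E^{1,0},
\end{equation}
form a subspace of $H^0(X,\mathcal O(jZ))$ of dimension at least $j-r+1$, for each $(X,\omega)\in U$.
\end{lemma}

\begin{proof}
By \eqref{eq:lift}, $\partial$ raises the order of a pole at a multiple zero $z_i$ by at most $m_i$, and it creates no poles off $Z$. So the polar divisor of $\partial^lF$ is at most $lZ$.

Let $z_i$ be a pole of $\partial F$. Then $\partial$ has a pole at $z_i$, of order $\mu\ge1$ say. After shrinking $U$, each further application of $\partial$ raises the order of the pole at $z_i$ by exactly $\mu+1$. Hence the polar parts of $\partial F,\dots,\partial^jF$ are linearly independent.

All of these functions are $E$-integrals, and $\dim E/E^{1,0}=r$. So a space of vectors $(a_l)$ of dimension at least $j-r$ gives periods in $E^{1,0}$. These periods can be cancelled by a suitable $F_0$. Adding the constants completes the count.
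\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Let $L_j\subset\C(X)$ be the subfield generated by $H^0(X,\mathcal O(jZ))$. For $j>r$, let $d_j=[\C(X):L_j]$. We use only finitely many $j$, so we may assume that these indices are constant on $U$.

By Lemma~\ref{lem:functions}, the field $L_{r+1}$ contains a nonconstant function of degree at most $2e(r+1)$. Hence $d_j\le2e(r+1)$ for all $j>r$. Since $d_{j+1}$ divides $d_j$, there is an integer $j$ with
\begin{equation}\label{eq:j}
2r+2\le j\le2r+2+\log_2(2e(r+1)),\qquad L_j=L_{j+1}.
\end{equation}

We claim that $d_j=1$. Suppose otherwise, and let $p:X\to Y$ be the family of maps defined by $L_j$. The field $\partial$ takes holomorphic sections of $H^0(X,\mathcal O(jZ))$ over $U$ to sections of $H^0(X,\mathcal O((j+1)Z))$, and these lie in $L_j$. So $\partial$ descends to a meromorphic vector field on the family of surfaces $Y$. It therefore commutes with the trace $\Tr$, which we define locally by summing over the sheets of $p$.

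By Lemma~\ref{lem:trace}, $\Tr F$ is constant along each surface $Y$, so it is a function on $U$. The same is then true of $\Tr(\partial^lF)=\partial^l\Tr F$ for every $l$. Lemma~\ref{lem:trace} also shows that $\Tr F_0$ is constant. Thus every function $G$ as in \eqref{eq:combination} has constant trace. But Lemma~\ref{lem:functions} provides a nonconstant such $G$ in $L_j$, and its trace is $d_jG$. This contradiction proves the claim.

So the linear system $|jZ|$ maps $X$ birationally onto a nondegenerate curve in $\PP^s$ of degree $D$, where
\[
D\le2ej,\qquad s\ge j-r .
\]
By \eqref{eq:j} we have $s-1\ge j/2$. Castelnuovo's bound \cite[Chapter~III, \S2]{ACGH} gives
\[
g\le\frac{(D-1)^2}{2(s-1)}\le\frac{(2ej)^2}{j}=4e^2j .
\]
The theorem follows from \eqref{eq:j}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}
Suppose first that $r\ge2e+4$. By Lemma~\ref{lem:primitive}, we may assume that $\M$ is primitive. Then
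\[
\dim V\ge r-\deg Z\ge r-2e\ge4 ,
\]
and $\M$ is standard by Theorem~\ref{thm:linear}. This proves (1).

Now let $\M$ be primitive and not standard. We have just seen that $r\le2e+3$. Choose $U$ so that $\dim V$ is constant on it. Since $r\ge3$, Theorem~\ref{thm:linear} shows that $V\ne E^{1,0}$, and in particular $e\ge1$. Using $e(e+2)\le4^e$, we deduce from Theorem~\ref{thm:genus} that
\[
g\le4e^2\bigl(4e+8+\log_2(4e(e+2))\bigr)\le4e^2(6e+10)\le64e^3 .
\]
This proves (2).
\end{proof}

\end{document}
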